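# The Efficiency Bound with Proportionally Many Parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Higher-order variances are normally used to rank estimators that agree to first order. We show that when the number of parameters $p$ is proportional to the sample size $n$, they add up to the efficiency bound itself. In smooth, exactly identified moment condition models, no estimator, biased or not, has local asymptotic minimax risk below $V=v_1+v_2+\cdots$. Here $v_1$ is the semiparametric variance bound and $v_k$ is the variance contributed by the $k$th-order influence function. If the series diverges, no estimator is uniformly $\sqrt n$-consistent. In analytic models, a bias correction of growing order attains the bound when $p/n$ is below a constant. In linear regression under misspecification, the bound has a closed form and is attained whenever an explicit operator has norm below one. For elliptical regressors with kurtosis parameter $\kappa$, it equals $\sigma^2/(1-\kappa p/n)$. Root-$n$ estimation is impossible once $p/n$ reaches $1/\kappa$, which can be far below one.

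## 1 Introduction

Bias corrections matter most when a model has many parameters. The bias of a plug-in estimator is typically of order $p/n$, which exceeds its standard error once $p$ is larger than $\sqrt n$. Several methods can remove this bias, and one would like to know how precise the corrected estimator can be. For fixed $p$, Hahn, Hughes, Kuersteiner and Newey (2022), henceforth HHKN, compare corrections by their second-order variance. That term has relative size $p/n$. When $p$ is proportional to $n$, terms of every order contribute, and the semiparametric bound no longer describes what is feasible.

We find the bound that replaces it: the sum of the variances of all orders. The lower bound holds for every estimator, every positive limit of $p/n$, and arbitrarily small neighborhoods of the data distribution. It requires no Gaussian design, stochastic expansion or restriction on bias. We also give conditions under which a bias-corrected estimator attains it.

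One implication is that the extra variance of bias correction cannot be avoided by tolerating some bias. A second is that an inefficiency which is of second order in HHKN becomes a first-order loss. Averaging two half-sample estimators multiplies the $k$th term by $2^{k-1}$.

A third implication is a limit on what bias correction can do. The series may diverge while least squares is still well defined. In one regression below this happens at $p/n=4/13$. Below that ratio the bound is attained, and from that ratio on no method gives uniform $\sqrt n$-consistency.

### 1.1 Related literature

Semiparametric bounds come from least favorable parametric submodels (Stein, 1956; Chamberlain, 1987; Newey, 1990). Such submodels cannot give more than $v_1$. The higher-order bounds of Bhattacharyya (1946) and Pfanzagl and Wefelmeyer (1978), like the comparisons in HHKN, concern fixed dimension and estimators with restricted bias.

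Mixtures of distributions have been used to find minimax *rates* for functionals, for example by Robins, Tchetgen Tchetgen, Li and van der Vaart (2009), Cai and Guo (2017), and Verzelen and Gassiat (2018). Exact bounds with many nuisance parameters are known for Gaussian linear instrumental variable models (Hahn, 2002; Chioda and Jansson, 2009). We know of no earlier exact bound for general moment conditions with $p$ proportional to $n$.

On the estimation side, Cattaneo, Jansson and Ma (2019) and Lin et al. (2024) study the jackknife with growing $p$. Chang and Kuchibhotla (2026) reach $p\log^2n=o(n)$ for regression coefficients; see also Koltchinskii and Li (2023) and Liu et al. (2026). The limiting variance in these functional estimation results is still $v_1$. Results with $p$ proportional to $n$ typically rely on a correctly specified conditional mean (Cattaneo, Jansson and Newey, 2018) or a restricted design (Chen, Liu and Mukherjee, 2024).

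The form of our estimator is not new. It is a higher-order influence function estimator (Robins, Li, Tchetgen and van der Vaart, 2008), closely related to the orthogonal moments of Bonhomme, Jochmans, Newey and Weidner (2026), who also expand in trees. Its linear version resembles that of Kong and Valiant (2018). Our lower bound uses the van Trees argument (Gill and Levit, 1995), and its tree structure is reminiscent of Bayes risk calculations in spiked matrix models (Montanari and Wein, 2022). The new step is a mixture whose Fisher information we can bound sharply without computing a posterior.

Section 2 gives the bound and Section 3 an estimator that attains it. Section 4 treats linear regression, and Section 5 concludes. The appendices contain the remaining proofs and the regularity conditions.

## 2 Efficiency with many parameters

### 2.1 Higher-order variances

The data $Z_1,\dots,Z_n$ are i.i.d. with distribution $P$. The vector $\beta_0\in\mathbb R^p$ solves the $p$ equations $E[\psi(Z,\beta_0)]=0$, and the parameter of interest is the scalar $\theta_0=f(\beta_0)$. All of these objects may depend on $n$, and $p/n\to\gamma\in(0,\infty)$. Condition 1 in Appendix C requires bounded directional derivatives of $\psi$ and $f$ and an invertible Jacobian $J$. It covers misspecified linear, logit and Poisson regressions with sub-Gaussian regressors.

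Let $\mathcal H$ be the space of mean-zero functions in $L^2(P)$. For small $g\in\mathcal H$, let $\beta(g)$ be the solution near $\beta_0$ of
$$E[(1+g(Z))\psi(Z,\beta)]=0,$$
and put $\vartheta(g)=f(\beta(g))$. If $dQ=(1+g)dP$ is a probability distribution, then $\vartheta(g)$ is the value $\theta(Q)$ of the parameter at $Q$. The derivatives of $\vartheta$ have symmetric kernels $\theta_k^g\in\mathcal H^{\otimes k}$:
$$D^k\vartheta(g)[g_1,\dots,g_k]=\langle\theta^g_k,\,g_1\otimes\cdots\otimes g_k\rangle .$$
The kernel $\theta_k=\theta_k^0$ is the $k$th-order influence function.

Let $U_n[h]$ be the average of $h(Z_{i_1},\dots,Z_{i_k})$ over the $(n)_k=n!/(n-k)!$ ordered tuples of distinct indices. Removing the own-observation terms from the usual stochastic expansion leads to
$$\theta^*_K=\theta_0+\sum_{k=1}^K\frac{U_n[\theta_k]}{k!}.$$
Its terms are uncorrelated, and $n$ times the variance of the $k$th is
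$$v_{k,n}=\frac{n\|\theta_k\|^2}{k!\,(n)_k}.$$
Thus $v_{1,n}$ is the sandwich variance. For a scalar MLE, $v_{2,n}=\Upsilon/(n-1)$, where $\Upsilon$ is the higher-order variance in HHKN.

Lemma 1 below gives $v_{k,n}=O((p/n)^{k-1})$ for each $k$. Passing to a subsequence if necessary, we assume that the limits exist, and write
$$v_k=\lim_{n\to\infty}v_{k,n},\qquad V_K=\sum_{k=1}^Kv_k,\qquad V=\sum_{k=1}^\infty v_k\in[0,\infty].$$

**Example 1: Elliptical regressors.** Let $X=RU$, where $U$ is uniform on the sphere of radius $\sqrt p$. The scalar $R$ is bounded and independent of $U$, with $E[R^2]=1$ and $E[R^4]=\kappa$. Let $Y=X'\beta_0+\varepsilon$, with $|\beta_0|$ bounded and $\varepsilon\sim N(0,\sigma^2)$ independent of $X$. The parameter is one coefficient of the linear projection of $Y$ on $X$. Section 4 shows that $v_k=\sigma^2(\kappa\gamma)^{k-1}$.

### 2.2 The efficiency bound

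We measure risk over the neighborhoods
$$\mathcal N_\delta=\{Q:\ |dQ/dP-1|\le\delta\}.$$
An estimator may depend on $P$ and $\delta$.

**Theorem 1.** *Let Condition 1 hold. For every sequence of estimators $\hat\theta$ and every sufficiently small $\delta>0$:*

*(a)*
$$\lim_{\Gamma\to\infty}\liminf_{n\to\infty}\sup_{Q\in\mathcal N_\delta}E_Q\big[\min\{n(\hat\theta-\theta(Q))^2,\Gamma\}\big]\ge V .$$

*(b) Whenever $0<V'<V$,*
$$\liminf_{n\to\infty}\sup_{Q\in\mathcal N_\delta}Q^n\Big(|\hat\theta-\theta(Q)|\ge\tfrac14\sqrt{V'/n}\Big)\ge\tfrac15 .$$

*In particular, if $V=\infty$, no estimator is $\sqrt n$-consistent uniformly over $\mathcal N_\delta$.*

The proof replaces the least favorable parametric submodel by a one-parameter family of mixtures.

**Proposition 1.** *Let Condition 1 hold and fix $K$. There is a constant $C$ with the following property. For every small $\eta>0$ there is $s_0>0$ such that, for all large $n$, there are random functions $g_s\in\mathcal H$, $|s|\le s_0$, with $\|g_s\|_\infty\le C\eta$ that satisfy (i)–(iii).*

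*Write $m(s)=E[\vartheta(g_s)]$. Let $E_s$ denote expectation when $g_s$ is drawn first and the sample is then drawn from $(1+g_s)dP$.*

*(i) $|m'(s)-V_K|\le C\eta$.*

*(ii) $\operatorname{Var}(\vartheta(g_s))\le C\eta^2/n$.*

*(iii) For every bounded statistic $\varphi$, $\ \big|\frac{d}{ds}E_s[\varphi]\big|^2\le n(V_K+C\eta)\operatorname{Var}_s(\varphi)$.*

*Proof.* See Appendix A. ∎

*Proof of Theorem 1.* We may assume $V>0$. Fix $K$ with $V_K>0$, and take $\eta$ so small that $C\eta\le\delta$ and $C\eta<V_K$.

(a) Fix $L>0$. On $|s|\le L/\sqrt n$, consider the density
$$\lambda(s)=\frac{\sqrt n}{L}\cos^2\Big(\frac{\pi\sqrt n\,s}{2L}\Big),\qquad \int\frac{(\lambda')^2}{\lambda}=\frac{\pi^2n}{L^2}.$$
By (i), the values $m(s)$ fill an interval of length at most $4LV_K/\sqrt n$. Let $\varphi$ be the projection of $\hat\theta$ on this interval, and let $\mathcal R=\int E_s[(\varphi-m(s))^2]\lambda(s)\,ds$. Integration by parts, (i), (iii) and the Cauchy–Schwarz inequality give
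$$V_K-C\eta\le\int m'\lambda=\int(E_s\varphi)'\lambda+\int(E_s\varphi-m)\lambda'\le\sqrt{n\mathcal R}\,\Big(\sqrt{V_K+C\eta}+\frac\pi L\Big).$$
We also have
$$\sqrt n|\varphi-m(s)|\le\min\{\sqrt n|\hat\theta-\vartheta(g_s)|,\,4LV_K\}+\sqrt n|\vartheta(g_s)-m(s)|.$$
By (ii), for $\Gamma\ge(4LV_K)^2$, the square root of the supremum in (a) is therefore at least $\sqrt{n\mathcal R}-\sqrt C\eta$. Let $n\to\infty$ and $\Gamma\to\infty$. Then let $L\to\infty$, $\eta\to0$ and $K\to\infty$.

(b) Choose $K$ with $V_K>V'$, and put $s_1=\frac12\{n(V_K+C\eta)\}^{-1/2}$. By (iii), the probability of any event differs by at most $1/2$ between $s_1$ and $-s_1$. By (i), $m(s_1)-m(-s_1)\ge\sqrt{V'/n}$ for small $\eta$.

Consider the event that $\hat\theta$ exceeds the midpoint of these two values. For one of $s=\pm s_1$, it follows that $|\hat\theta-m(s)|\ge\frac12\sqrt{V'/n}$ with probability at least $1/4$. By (ii), for small $\eta$, $|\vartheta(g_s)-m(s)|>\frac14\sqrt{V'/n}$ has probability at most $1/20$. ∎

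The idea behind Proposition 1 is visible at order two. Suppose $\theta_2$ is the symmetrization of $a(z_1)'b(z_2)$, where $a$ and $b$ take values in $\mathbb R^p$. Draw $\zeta\sim N(0,I/p)$, and perturb $P$ by $\eta\,\zeta'b+(s/\eta)\,\zeta'a$. If $\zeta$ were known, the score for $s$ would be a sample average. Since $\zeta$ is unknown, we may integrate by parts in $\zeta$. This turns the score into $p^{-1}\sum_{i\ne j}a(Z_i)'b(Z_j)$, up to a small error.

At order $k$ the influence function is a sum of trees, and we hide one Gaussian vector on each edge. Giving the nodes very different strengths makes all unwanted terms negligible.

## 3 Efficient bias correction

### 3.1 Attaining the bound

Fix a starting value $b\in\mathbb R^p$ and a $p\times p$ matrix $G$. For $t\in\mathbb R^k$ near zero, let $\beta_t$ solve
$$\beta=b+\sum_{i=1}^kt_i\{\beta-b-G\psi(z_i,\beta)\}.$$
Define
$$H_k(z_1,\dots,z_k)=\frac1{k!}\frac{\partial^kf(\beta_t)}{\partial t_1\cdots\partial t_k}\Big|_{t=0},\qquad \tilde\theta=f(b)+\sum_{k=1}^{K_n}U_n[H_k],$$
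with $K_n=\lceil(\log n)^2\rceil$. The first term of the sum is a one-step update, and the others remove its bias. We say that $\tilde\theta$ *attains the bound* if $V<\infty$ and
$$\lim_{\delta\to0}\limsup_{n\to\infty}\sup_{Q\in\mathcal N_\delta}nE_Q[(\tilde\theta-\theta(Q))^2]=V .$$

Condition 2 asks that $\psi$ and $f$ be analytic on a complex ball of radius $r$, with bound $M$. It covers Poisson regression and the probit quasi-score $X(\Phi(X'\beta)-Y)$ with sub-Gaussian regressors.

**Theorem 2.** *Let Conditions 1 and 2 hold. There are $\gamma_0,\delta_0>0$, depending only on $r$ and $M$, such that $\tilde\theta$ attains the bound whenever $\gamma<\gamma_0$ and the nonrandom starting values satisfy*
$$|b-\beta_0|\le\delta_0,\qquad\|G\|\le M,\qquad\|I-GJ\|\le1-1/M.$$

*Proof.* See Appendix B. ∎

The starting values need not be consistent. Since $(b,G)=(\beta_0,J^{-1})$ always qualifies, $V$ is the exact local asymptotic minimax risk in these models when $\gamma<\gamma_0$.

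### 3.2 Inefficient bias correction

Suppose that $\tilde\theta$ is computed on each half of the sample and the two results are averaged. Halving $n$ multiplies $v_k$ by $2^{k-1}$. When Theorem 2 applies to the half samples, the limiting risk is therefore
$$v_1+2v_2+4v_3+\cdots.$$
The factor two is the one that HHKN find for the split-sample jackknife. With $\gamma>0$ the loss is of first order.

## 4 Linear regression

Let $\psi=X(X'\beta-Y)$ and $\theta=c'\beta$ with $|c|=1$. The conditional mean of $Y$ need not be linear. Write
$$\Sigma=E[XX'],\qquad x=\Sigma^{-1/2}X,\qquad\varepsilon=Y-X'\beta_0,\qquad w=c'\Sigma^{-1}X,$$
so that $\theta_1=w\varepsilon$. Define an operator on $L^2(P)$ by
$$(\mathcal Lh)(Z_1)=n^{-1}E\big[(x_1'x_2)^2h(Z_2)\mid Z_1\big].$$
Its kernel is the population counterpart of the squared entries of the hat matrix. Its norm is
$$\|\mathcal L\|=\sup_{\|N\|_F=1}\frac{E[(x'Nx)^2]}n\ \ge\ \frac{E|x|^4}{np}\ \ge\ \frac pn , \tag{1}$$
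where $\|\cdot\|_F$ is the Frobenius norm.

With $b=0$ and $G=aI$, the estimator needs no preliminary fit:
$$\tilde\theta=\sum_{k=1}^{K_n}U_n\big[a\,c'(I-aX_1X_1')\cdots(I-aX_{k-1}X_{k-1}')X_kY_k\big].$$
We take $a=1/(2M)$, where $M$ is the constant in Condition 3.

**Theorem 3.** *Let Condition 3 hold.*

*(a) For each $k\ge2$,*
$$v_{k,n}=\langle w^2,\mathcal L^{k-1}\varepsilon^2\rangle+\langle w\varepsilon,\mathcal L^{k-1}w\varepsilon\rangle+O(n^{-1/2}).$$

*(b) If $\limsup\|\mathcal L\|<1$, then $\tilde\theta$ attains the bound, and*
$$V=\lim_{n\to\infty}\Big\{\langle w\varepsilon,(I-\mathcal L)^{-1}w\varepsilon\rangle+\langle w^2,\mathcal L(I-\mathcal L)^{-1}\varepsilon^2\rangle\Big\}.$$

*Proof.* See Appendix B. ∎

**Example 1, continued.** Here $\Sigma=I$, and direct calculation gives
$$\mathcal L(w\varepsilon)=0,\qquad\mathcal L\varepsilon^2=\sigma^2\frac pnR^2,\qquad\mathcal LR^2=\kappa\frac pnR^2,\qquad\langle w^2,R^2\rangle=\kappa.$$
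Hence $v_k=\sigma^2(\kappa\gamma)^{k-1}$. For symmetric $N$,
$$E[(X'NX)^2]=\frac{\kappa p}{p+2}\{(\operatorname{tr}N)^2+2\|N\|_F^2\}\le\kappa p\|N\|_F^2,$$
so $\|\mathcal L\|=\kappa p/n$. Theorems 1 and 3 now settle this example for every $\gamma$.

**Corollary 1.** *In Example 1, if $\kappa\gamma<1$, the local asymptotic minimax risk is $\sigma^2/(1-\kappa\gamma)$ and $\tilde\theta$ attains it. If $\kappa\gamma\ge1$, no estimator is $\sqrt n$-consistent uniformly over any $\mathcal N_\delta$.*

For $\kappa=1$, the bound is the familiar degrees-of-freedom formula $\sigma^2/(1-\gamma)$. If instead $R=1/2$ with probability $4/5$ and $R=2$ otherwise, then $\kappa=13/4$ and the threshold is $\gamma=4/13$. This does not conflict with results that assume a linear conditional mean, because $\mathcal N_\delta$ contains slightly misspecified distributions.

## 5 Summary

When parameters are proportional in number to observations, the sum of the higher-order variances is a lower bound on the local minimax risk of every estimator. The bound is exact in analytic models with small $p/n$, and in linear regression whenever $\|\mathcal L\|$ stays below one. Its divergence rules out uniform root-$n$ estimation by any method.

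Some questions remain open. In nonlinear models, we have not shown attainability over the whole range in which the series converges, and we have taken the starting values as given. We have not addressed computation. Overidentified models and panels with fixed effects are outside our conditions.

## Appendix A. Proof of Proposition 1

Throughout, $|\cdot|$ is the Euclidean norm and $e_1,\dots,e_p$ are the coordinate vectors. In this appendix, constants may depend on $K$ but not on $n$ or $\eta$.

We use two standard facts about $\zeta\sim N(0,I/p)$. If $F$ is continuously differentiable, and $F$ and $\nabla F$ grow polynomially, then
$$E[\zeta_aF(\zeta)]=p^{-1}E[\partial_aF(\zeta)],\qquad\operatorname{Var}F(\zeta)\le p^{-1}E|\nabla F(\zeta)|^2 . \tag{A.1}$$

### A.1 Tree kernels

Take a tree on the nodes $1,\dots,k$. To each node $j$ attach a map $A_j$ with values in $L^2(P)$, multilinear in one vector of $\mathbb R^p$ for each edge at $j$. Let $\|A_j\|_q$ be the supremum of its $L^q$ norm over unit arguments. The associated *tree kernel* is
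$$h(z_1,\dots,z_k)=\sum_{a}\prod_{j=1}^kA_j[e_{a(\ell)}:\ell\ni j](z_j),$$
where the sum is over all assignments $a$ of a coordinate to each edge $\ell$. It satisfies
$$\|h\|\le p^{(k-1)/2}\prod_j\|A_j\|_2 . \tag{A.2}$$
To see this, root the tree and contract from the leaves. A non-root node $j$ passes to its parent the vector $y_j$ with coordinates $A_j[e_a,y_i:i\text{ a child of }j](Z_j)$. By independence,
$$E|y_j|^2\le p\|A_j\|_2^2\prod_iE|y_i|^2.$$
At the root the same bound holds without the factor $p$.

**Lemma 1.** *Under Condition 1 there is $\rho>0$ such that $\vartheta$ is smooth on $\|g\|\le\rho$. On this ball, $\theta_k^g$ is a sum of at most $C_k$ tree kernels, whose trees do not depend on $g$. Their node maps take values in $\mathcal H$ and satisfy $\|A_j^g\|_q\le C_k$ and $\|A_j^g-A_j^0\|_2\le C_k\|g\|$. Consequently,*
$$\|\theta_k^g\|\le C_kp^{(k-1)/2},\qquad\|\theta_k^g-\theta_k\|\le C_k\|g\|\,p^{(k-1)/2}.$$

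*Proof.* Let $\Psi_g(\beta)=E[(1+g)\psi(Z,\beta)]$. By Cauchy–Schwarz, $D^d\Psi_g-D^d\Psi_0$ has operator norm at most $M_d\|g\|$. For small $\rho$, the map $\beta\mapsto\beta-J^{-1}\Psi_g(\beta)$ is thus a contraction of a small ball around $\beta_0$. Its fixed point $\beta(g)$ is smooth by the implicit function theorem. With $J_g=D\Psi_g(\beta(g))$, both $|\beta(g)-\beta_0|$ and $\|J_g^{-1}-J^{-1}\|$ are at most $C\|g\|$.

For nonempty $S\subseteq\{1,\dots,k\}$, let $\beta_S$ be the derivative of $\beta(\cdot)$ at $g$ in the directions $g_j$, $j\in S$. Differentiating $\Psi_g(\beta(g))=0$ gives
$$\beta_S=-J_g^{-1}\Big(\sum_{\mathcal P}D^{|\mathcal P|}\Psi_g[\beta_B:B\in\mathcal P]+\sum_{j\in S}\sum_{\mathcal P'}E\big[g_j\,D^{|\mathcal P'|}\psi[\beta_B:B\in\mathcal P']\big]\Big).$$
Here $\mathcal P$ runs over partitions of $S$ with at least two blocks, and $\mathcal P'$ over partitions of $S\setminus\{j\}$. Substitute this recursively in the chain rule for $f(\beta(g))$.

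Each resulting term contracts tensors along a tree. There are $k$ *data vertices*, of the form $J_g^{-1}D^d\psi(z_j,\beta(g))$. We may center them because each $g_j$ has mean zero. The other vertices, $D^df$ and $J_g^{-1}D^d\Psi_g$, are nonrandom and have bounded operator norm.

Assign each vertex to the nearest data vertex, breaking ties by the smallest label. The cells are connected, so contracting each cell gives a tree on $k$ nodes. Put unit vectors on the edges leaving a cell, and contract its nonrandom vertices toward the data vertex. Each produces a nonrandom vector of bounded length, so Condition 1 bounds the result in $L^q$. Every tensor involved is Lipschitz in $g$ in the same norms, which gives the bound on $A_j^g-A_j^0$. The last display of the lemma follows from (A.2). ∎

### A.2 The mixture

Put $\tau_k=n\theta_k/(k!\,(n)_k)$ for $k\le K$. Then
$$\langle\theta_k,\tau_k\rangle=v_{k,n},\qquad k!\,(n)_k\|\tau_k\|^2=nv_{k,n},\qquad\|\tau_k\|\le Cp^{-(k-1)/2}. \tag{A.3}$$
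By Lemma 1, $\tau_k=\sum_Tc_T\,p^{-(k-1)}h_T$, a finite sum of tree kernels with $0<c_T\le C$. Below, $T$ runs over the trees of all orders $k\le K$.

Number the nodes of each tree so that each $j\ge2$ has exactly one neighbor $j^-<j$. Call the edge between them edge $j$. Renumbering permutes the arguments of $h_T$, which is harmless because we apply only symmetric forms to it. Put independent vectors $\zeta_{T,j}\sim N(0,I/p)$ on all edges. Let $a_{T,j}\in\mathcal H$ be the map at node $j$ evaluated at the vectors on its edges.

Let $\nu=(q-2)/2\in(0,1]$. Starting from $\bar t_K=1$, define downward
$$t_j=(\eta\,\bar t_j)^{2/\nu},\qquad\bar t_{j-1}=t_j\bar t_j .$$
Then $\bar t_j=t_{j+1}\cdots t_K$ and $t_1\le\dots\le t_K$. Also $t_j\le\eta\bar t_j$ and $t_j^{1/2}\le\eta$.

To keep the perturbation bounded, let $\chi_j(y)=t_j^{-1/2}\tanh(t_j^{1/2}y)$. Both $|1-\chi_j'(y)|$ and $|1-\chi_j(y)/y|$ are at most $\min(1,t_j^{1/2}|y|)\le\eta\bar t_j|y|^\nu$. Hölder's inequality gives, for $a,\tilde a\in L^q(P)$,
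$$\|(1-\chi_j'(a))\tilde a\|_2\le\eta\bar t_j\|a\|_q^\nu\|\tilde a\|_q,\qquad\|\chi_j(a)-a\|_2\le\eta\bar t_j\|a\|_q^{1+\nu}. \tag{A.4}$$

Let $\Pi$ denote centering under $P$, and define
$$g_s=\sum_T\sum_jt_{T,j}\,\Pi\chi_j(a_{T,j}).$$
For a tree of order $k$, the coefficients are
$$t_{T,1}=\frac{s\,c_T}{t_2\cdots t_k},\qquad t_{T,j}=t_j\quad(j\ge2).$$
Choose $s_0$, independent of $n$, so that $|t_{T,1}|\le t_1$ for $|s|\le s_0$. Then $\|g_s\|_\infty\le C\eta$. Since $q>2$, $g_s$ is a continuously differentiable $\mathcal H$-valued function of the Gaussian vectors, with derivatives of polynomial growth.

### A.3 Integration by parts along the trees

**Lemma 2.** *There are random kernels $\rho_k\in\mathcal H^{\otimes k}$, depending on $s$, with $E\|\rho_k\|^2\le C\eta^2p^{-(k-1)}$, such that*
$$\frac d{ds}E[F(g_s)]=\sum_{k=1}^KE\big[D^kF(g_s)[\tau_k+\rho_k]\big]$$
*for every $F$ with $K$ bounded continuous derivatives on the ball $\|g\|\le\rho$ of $\mathcal H$.*

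*Proof.* The left side equals
$$\sum_T\frac{c_T}{t_2\cdots t_k}E\big[DF(g_s)[\Pi\chi_1(a_{T,1})]\big].$$
Fix a tree $T$ of order $k$, and drop it from the notation.

Let $h^{(j)}$ be $p^{-(j-1)}$ times the kernel of the subtree on nodes $1,\dots,j$, with the Gaussian vectors placed on the edges that leave this subtree. Thus $h^{(1)}=a_1$ and $h^{(k)}=p^{-(k-1)}h_T$. By (A.4), $\Pi\chi_1(a_1)=h^{(1)}+r_1$, where $E\|r_1\|^2\le C(\eta\bar t_1)^2$.

For $j<k$, the kernel $h^{(j)}$ is linear in $\zeta_{j+1}$. Write $h^{(j)}=\sum_a\zeta_{j+1,a}h^{(j)}_a$, where $h_a^{(j)}$ does not involve $\zeta_{j+1}$. By (A.1),
$$E\big[D^jF(g_s)[h^{(j)}]\big]=E\Big[D^{j+1}F(g_s)\Big[\frac1p\sum_ah^{(j)}_a\otimes\frac{\partial g_s}{\partial\zeta_{j+1,a}}\Big]\Big].$$
Only node $j+1$ and its neighbor $i=(j+1)^-\le j$ depend on $\zeta_{j+1}$. The derivative of $g_s$ with respect to $\zeta_{j+1}$ in a direction $u$ is therefore $t_{j+1}A_{j+1}[u,\cdot]+\tilde A[u]$, where
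$$\tilde A[u]=t_{j+1}\Pi\big\{(\chi'_{j+1}(a_{j+1})-1)A_{j+1}[u,\cdot]\big\}+t_{T,i}\,\Pi\big\{\chi_i'(a_i)A_i[u,\cdot]\big\}.$$
Here $u$ is placed on edge $j+1$, and the other edges keep their Gaussian vectors.

The first part of the derivative produces $t_{j+1}h^{(j+1)}$. The second produces a remainder $r_{j+1}$. Given the Gaussian vectors, $r_{j+1}$ is $p^{-j}$ times a tree kernel on $j+1$ nodes, whose last node is a leaf with map $\tilde A$.

We have $t_{j+1}\bar t_{j+1}=\bar t_j$ and $|t_{T,i}|\le t_j\le\eta\bar t_j$. By (A.4), $\|\tilde A\|_2$ is at most $\eta\bar t_j$ times a fixed polynomial in the lengths of the Gaussian vectors. These lengths have bounded moments. So (A.2) gives
$$E\big[D^jF[h^{(j)}]\big]=E\big[D^{j+1}F[t_{j+1}h^{(j+1)}+r_{j+1}]\big],\qquad E\|r_{j+1}\|^2\le C(\eta\bar t_j)^2p^{-j}.$$

Apply this for $j=1,\dots,k-1$. The main term ends as $c_Tp^{-(k-1)}h_T$. The remainder $r_{j+1}$ carries the coefficient $c_T/(t_{j+1}\cdots t_k)\le C/\bar t_j$, and $r_1$ carries a coefficient at most $C/\bar t_1$. Sum over the trees, collect the remainders of each order, and symmetrize them. ∎

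### A.4 Verification of (i)–(iii)

Take $n$ so large that $|\sum_{k\le K}v_{k,n}-V_K|\le\eta$.

(i) Lemma 2 with $F=\vartheta$ gives
$$m'(s)=\sum_kE\langle\theta_k^{g_s},\tau_k+\rho_k\rangle.$$
By Lemma 1 and (A.3), this differs from $\sum_kv_{k,n}$ by at most $C\eta$.

(ii) We have $\|\theta_1^{g}\|\le C$ and $|t_{T,j}|\le\eta$. So the length of the gradient of $\vartheta(g_s)$ in the Gaussian vectors is at most $C\eta$ times a fixed polynomial in their lengths. Apply the variance bound in (A.1), and use $n/p\le C$.

(iii) Take $F(g)=\int\varphi\prod_{i=1}^n(1+g(z_i))\,dP^n$. For symmetric $\tau\in\mathcal H^{\otimes k}$ and $dQ=(1+g)dP$,
$$D^kF(g)[\tau]=E_Q[\varphi\,S_k(\tau)],\qquad S_k(\tau)=\sum_{i_1,\dots,i_k\text{ distinct}}\frac{\tau(Z_{i_1},\dots,Z_{i_k})}{\prod_l(1+g(Z_{i_l}))}.$$
Under $Q$, each summand has mean zero in each of its arguments. The $S_k$ are therefore centered and mutually orthogonal, and
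$$E_Q[S_k(\tau)^2]\le(1-C\eta)^{-k}k!\,(n)_k\|\tau\|^2.$$
By Lemma 2, $\frac d{ds}E_s[\varphi]=E_s[\varphi S]$, where $S=\sum_kS_k(\tau_k+\rho_k)$ and $E_s[S]=0$. Since $n/p\le C$, we have $k!\,(n)_kE\|\rho_k\|^2\le C\eta^2n$. With (A.3), this gives $E_s[S^2]\le n(V_K+C\eta)$. The Cauchy–Schwarz inequality completes the proof. ∎

## Appendix B. Proofs of Theorems 2 and 3

### B.1 A common reduction

Write $\Psi=E[\psi(Z,\cdot)]$ and $\xi_i=\psi(Z_i,\cdot)-\Psi$. For complex $t$ and a perturbation $\Delta$ of the function $\Psi$, let $\Theta(t,\Delta)=f(\beta)$, where
$$\beta=b+t\{\beta-b-G(\Psi+\Delta)(\beta)\}. \tag{B.1}$$
Write its Taylor series in $\Delta$ as $\sum_k\Theta_k(t)[\Delta,\dots,\Delta]$, with symmetric $k$-linear forms $\Theta_k(t)$. Put
$$\mathcal U_0(t)=\Theta(t,0),\qquad\mathcal U_k(t)=U_n\big[\Theta_k(t)[\xi_1,\dots,\xi_k]\big].$$

**Lemma 3.** *Let Condition 1 hold. Suppose there are $t_*>1$, $\lambda<1$, $\delta>0$ and $C$ such that the following holds for large $n$, with any $Q\in\mathcal N_\delta$ in place of $P$. The function $\Theta$ is holomorphic near $\{|t|\le t_*\}\times\{0\}$, and on that set*
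$$|\mathcal U_0(t)|\le C,\qquad nE|\mathcal U_k(t)|^2\le C\lambda^k\quad(1\le k\le K_n). \tag{B.2}$$
*Then $\tilde\theta$ attains the bound.*

*Proof.* Let $\mathcal U(t)=\sum_{k\le K_n}\mathcal U_k(t)$. At $t=1$, (B.1) says that $\beta$ is a root of $\Psi+\Delta$. Hence $\mathcal U(1)=\theta^*_{K_n}$.

The kernel $H_j$ is symmetric and is affine in each function $\psi(z_i,\cdot)$. Replacing each of these functions by $\Psi+\Delta$ gives the coefficient of $t^j$ in $\Theta(t,\Delta)$. Expanding $\psi(Z_i,\cdot)=\Psi+\xi_i$ then shows that, for $1\le j\le K_n$, the coefficient of $t^j$ in $\mathcal U(t)$ is $U_n[H_j]$.

Thus $\tilde\theta$ is the Taylor polynomial of $\mathcal U$ of degree $K_n$, evaluated at $t=1$. By (B.2), $\mathcal U$ is bounded in $L^2$ on $|t|=t_*$. Cauchy's formula gives
$$E[(\tilde\theta-\theta^*_{K_n})^2]\le Ct_*^{-2K_n}=o(1/n).$$
The same holds at each $Q\in\mathcal N_\delta$. So, uniformly in $Q$,
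$$nE_Q[(\tilde\theta-\theta(Q))^2]=\sum_{k\le K_n}v_{k,n}(Q)+o(1),\qquad v_{k,n}(Q)\le C\lambda^k .$$

At $dQ=(1+g)dP$, the $k$th influence function is $\theta_k^g$ centered under $Q$ in each argument. Centering is a projection and $dQ/dP\le1+\delta$, so Lemma 1 gives $v_{k,n}(Q)\le v_{k,n}+C_k\delta$. Dominated convergence yields the upper bound $V<\infty$, and Theorem 1 gives equality. ∎

### B.2 Proof of Theorem 2

For small $\delta$, every $Q\in\mathcal N_\delta$ satisfies the hypotheses with $(r/2,2M,2\delta_0)$ in place of $(r,M,\delta_0)$. It therefore suffices to verify (B.2) at $P$, with constants depending only on $r$ and $M$.

Let $\mathbb B$ be the space of continuous maps from the complex ball $|\beta-\beta_0|\le r/2$ to $\mathbb C^p$ that are holomorphic in its interior, with the supremum norm. The mean value inequality and Condition 2 give $E\|\xi_1\|^2<\infty$.

Take $t_*=1+1/(8M)$, and let $|t|\le1+1/(4M)$ and $\|\Delta\|\le\rho_1$. On $|\beta-b|\le r_1$, Cauchy's estimates bound the derivative of the right side of (B.1) by
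$$\Big(1+\frac1{4M}\Big)\Big(1-\frac1M+C(r_1+\delta_0+\rho_1)\Big).$$
That map moves $b$ by at most $C(\delta_0+\rho_1)$. Choose $r_1$ small, and then $\delta_0$ and $\rho_1$ smaller. The map is then a contraction of the ball into itself. So $\Theta$ is holomorphic and bounded by $M$, being a uniform limit of such functions. Cauchy's estimates and polarization give
$$|\Theta_k(t)[\Delta_1,\dots,\Delta_k]|\le M(e/\rho_1)^k\prod_j\|\Delta_j\|.$$

Let $\{\phi_a\}$ be an orthonormal basis of $\mathcal H$, and put $\Delta_a=E[\phi_a(Z_1)\xi_1]\in\mathbb B$. Let $\Xi_L=\sum_{a\le L}\omega_a\Delta_a$, with independent standard complex normal $\omega_a$. For a symmetric array $y$ of order $j$, the classical complex Gaussian identity is
$$E\Big|\sum y_{a_1\dots a_j}\omega_{a_1}\cdots\omega_{a_j}\Big|^2=j!\sum|y_{a_1\dots a_j}|^2.$$
Since $\|E[g\xi_1]\|\le M\|g\|$ for $g\in\mathcal H$, duality gives $E|\ell(\xi_1)|^2\le M^2\|\ell\|^2$ for every bounded linear functional $\ell$ on $\mathbb B$. Parseval's identity then yields
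$$E|\Theta_k[\xi_1,\dots,\xi_k]|^2=\lim_{L\to\infty}\frac{E|\Theta_k[\Xi_L,\dots,\Xi_L,\xi_1]|^2}{(k-1)!}\le\frac{C^k}{(k-1)!}\sup_LE\|\Xi_L\|^{2k-2}.$$

The norm $\|\Xi_L\|$ is the supremum of the Gaussian process $\operatorname{Re}u'\Xi_L(\beta)$ over $|u|\le1$ and $|\beta-\beta_0|\le r/2$. By Bessel's inequality and Cauchy's estimates, its variance is at most $C$. Its increments have standard deviation at most $C(|u-\tilde u|+|\beta-\tilde\beta|)$.

We use two standard results (Boucheron, Lugosi and Massart, 2013). The Sudakov–Fernique inequality says that a centered Gaussian process with smaller increments has smaller expected supremum. Comparison with a linear process on $\mathbb R^{4p}$ gives $E\|\Xi_L\|\le C\sqrt p$. Gaussian concentration says that the supremum is sub-Gaussian about its mean, with the maximal variance as parameter. This gives $E\|\Xi_L\|^{2j}\le(C(p+j))^j$.

Therefore
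$$nE|\mathcal U_k(t)|^2=\frac{n\,k!}{(n)_k}E|\Theta_k[\xi_1,\dots,\xi_k]|^2\le C\Big(\frac{C(p+k)}n\Big)^{k-1}.$$
This is (B.2) when $\gamma_0$ is small. ∎

### B.3 Proof of Theorem 3(a)

Put $W=xx'-I$ and $\alpha=\Sigma^{-1/2}c$. Then
$$\vartheta(g)-\theta_0=\alpha'(I+E[gW])^{-1}E[gx\varepsilon].$$
So $\theta_k/k!$ is the symmetrization of $h=(-1)^{k-1}\alpha'W_1\cdots W_{k-1}x_k\varepsilon_k$. Hence
$$v_{k,n}=\frac n{(n)_k}\sum_\pi E[h\,h_\pi],$$
where $\pi$ runs over permutations of the arguments.

Replacing any $W_j$ by $-I$ removes a node. By (A.2), $h$ is therefore within $O(p^{(k-2)/2})$ in $L^2$ of $(-1)^{k-1}h^\circ$, where
$$h^\circ=w_1(x_1'x_2)\cdots(x_{k-1}'x_k)\varepsilon_k .$$
For the identity and the reversal, $E[h^\circ h^\circ_\pi]$ equals $n^{k-1}$ times the two inner products in the statement.

For any other $\pi$, the two paths have different edge sets, so some edge $\{i,j\}$ occurs exactly once. Each observation enters $h^\circ h_\pi^\circ$ through four factors. Integrate out the observations one at a time, using Hölder's inequality and $|x|\le C\sqrt p$. Each of the $2k-2$ edges costs at most $C\sqrt p$.

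The edge $\{i,j\}$ can be removed more cheaply. Integrate out $Z_i$ first, without taking absolute values. This gives $x_j'y$, where $y$ does not depend on $Z_j$ and $|y|\le Cp^{(d-1)/2}$, with $d$ the number of edges at $i$. Integrating out $Z_j$ next removes this edge at cost $O(1)$. So $E[h^\circ h^\circ_\pi]=O(p^{k-3/2})$, which proves (a). ∎

### B.4 Proof of Theorem 3(b)

By (1), moving to $Q\in\mathcal N_\delta$ multiplies $\|\mathcal L\|$ by at most $(1+\delta)/(1-\delta)^2$. The other constants also change only slightly. So we again verify (B.2) at $P$.

Equation (B.1) is now linear. Let
$$B=ta\Sigma\{I-t(I-a\Sigma)\}^{-1}.$$
Its eigenvalues are $t\mu/(1-t(1-\mu))$, where the eigenvalues $\mu$ of $a\Sigma$ lie in $[1/(4M^2),1]$. For $t_*$ close to one, $\|B\|^2\|\mathcal L\|\le\lambda_1<1$ on $|t|\le t_*$.

The solution $\beta_t$ of (B.1) at $\Delta=0$ is bounded, and so is $\mathcal U_0(t)$. Let $\ell_i$ be $x_i(Y_i-X_i'\beta_t)$ minus its mean. For sets $S$ of observations, define
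$$F_{\{i\}}=\ell_i,\qquad F_S=\sum_{i\in S}W_iBF_{S\setminus\{i\}}.$$
Each $F_S$ has mean zero in each of its observations. Expanding the inverse in (B.1) shows that the kernel of $\mathcal U_k(t)$ is $\pm\alpha'BF_{\{1,\dots,k\}}/k!$.

*A weighted norm.* Let $\mathcal K(N)=n^{-1}E[(x'Nx)xx']$. By (1), $\mathcal K$ has norm $\|\mathcal L\|$ with respect to the Frobenius norm. The map $\mathcal K_B(N)=B^*\mathcal K(N)B$ preserves positive semidefiniteness and has norm at most $\lambda_1$ in the same sense.

By Cauchy–Schwarz and (1), the operator norm of $\mathcal K(N)$ is at most $Cn^{-1/2}\|N\|_F$. Since $\|I\|_F=\sqrt p$, it follows that $\|\mathcal K_B^j(I)\|\le C\lambda_1^j$. Fix $\lambda_2\in(\lambda_1,1)$, and put
$$N=\sum_{j\ge0}\lambda_2^{-j}\mathcal K_B^j(I).$$
Then $I\preceq N\preceq CI$ and $\mathcal K_B(N)\preceq\lambda_2N$.

*The recursion.* Let $\mu_j=E[F_S^*NF_S]$ for $|S|=j$, so that $\mu_1\le Cp$. For $S=\{1,\dots,j+1\}$, write $F_S=\sum_iW_iy_i$ with $y_i=BF_{S\setminus\{i\}}$. Since $E[WNW]=n\mathcal K(N)-N$, each diagonal term of $\mu_{j+1}$ is at most $n\lambda_2\mu_j$.

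Consider the cross term $E[y_1^*W_1NW_2y_2]$. The identity parts of $W_1$ and $W_2$ contribute zero, because $y_2$ is centered in $Z_1$ and $y_1$ is centered in $Z_2$. Use $2|yz|\le|y|^2+|z|^2$ and symmetry, and then integrate out $Z_1$:
$$\big|E[(y_1^*x_1)(x_1'Nx_2)(x_2'y_2)]\big|\le E\big[|x_1'Nx_2|\,|x_1'y_1|^2\big]\le CE\big[|x_2||y_1|^2\big]\le C\sqrt p\,\mu_j .$$
Thus
$$\mu_{j+1}\le(j+1)(n\lambda_2+Cj\sqrt p)\mu_j.$$
Since $K_n\sqrt p=o(n)$, there is $\lambda_3<1$ such that $\mu_j\le Cj!\,(n\lambda_3)^j$ for $j\le K_n$.

For $k\ge2$, the triangle inequality and the fourth-moment bound give $E|\alpha'BF_{\{1,\dots,k\}}|^2\le Ck^2\mu_{k-1}$. For $k=1$ the left side is at most $C$. Because $(n)_k/n^k\to1$ uniformly over $k\le K_n$,
$$nE|\mathcal U_k(t)|^2=\frac{n\,E|\alpha'BF_{\{1,\dots,k\}}|^2}{k!\,(n)_k}\le Ck\lambda_3^{k}.$$
This proves (B.2) with any $\lambda\in(\lambda_3,1)$. The formula for $V$ follows from part (a) by dominated convergence. ∎

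## Appendix C. Regularity conditions

All constants are independent of $n$. The observations are Euclidean random vectors, $p/n\to\gamma\in(0,\infty)$, and the limits $v_k$ exist.

**Condition 1.** There are $r>0$, $q\in(2,4]$ and $M_0,M_1,\dots$ such that:

(i) The functions $\psi(z,\cdot)$ and $f$ are infinitely differentiable on the ball $|\beta-\beta_0|<r$.

(ii) For every $d\ge0$, every $\beta$ in that ball and all unit vectors $u_0,\dots,u_d$,
$$\|u_0'D^d\psi(Z,\beta)[u_1,\dots,u_d]\|_q\le M_d,\qquad|D^df(\beta)[u_1,\dots,u_d]|\le M_d .$$

(iii) The matrix $J=E[D\psi(Z,\beta_0)]$ satisfies $\|J^{-1}\|\le M_0$.

**Condition 2.** The functions $\psi(z,\cdot)$ and $f$ extend holomorphically to the complex ball $|\beta-\beta_0|<r$. For some $M\ge\max(1,M_0)$, every $\beta$ in that ball and every complex unit vector $u$,
$$\|u'\psi(Z,\beta)\|_2\le M,\qquad|f(\beta)|\le M.$$

**Condition 3.** There are $M\ge1$ and $q\in(2,4]$ such that:

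(i) The eigenvalues of $\Sigma$ lie in $[1/M,M]$.

(ii) $\|Y\|_{2q}\le M$, and $\|u'X\|_{2q}\le M$ for every unit vector $u$.

(iii) $|X|\le M\sqrt p$ almost surely.

Condition 3 implies Condition 1 for linear regression, by Hölder's inequality.

## References

Bhattacharyya, A. (1946). On some analogues of the amount of information and their use in statistical estimation. *Sankhyā* 8.

Bonhomme, S., K. Jochmans, W. K. Newey and M. Weidner (2026). Higher-order Neyman orthogonality in moment-condition models. arXiv:2605.10842.

Boucheron, S., G. Lugosi and P. Massart (2013). *Concentration Inequalities*. Oxford University Press.

Cai, T. T. and Z. Guo (2017). Confidence intervals for high-dimensional linear regression: minimax rates and adaptivity. *Annals of Statistics* 45.

Cattaneo, M. D., M. Jansson and X. Ma (2019). Two-step estimation and inference with possibly many included covariates. *Review of Economic Studies* 86.

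Cattaneo, M. D., M. Jansson and W. K. Newey (2018). Inference in linear regression models with many covariates and heteroscedasticity. *Journal of the American Statistical Association* 113.

Chamberlain, G. (1987). Asymptotic efficiency in estimation with conditional moment restrictions. *Journal of Econometrics* 34.

Chang, W. and A. K. Kuchibhotla (2026). Sharp debiasing for smooth functional estimation in Banach spaces. arXiv:2604.01470.

Chen, X., L. Liu and R. Mukherjee (2024). Method-of-moments inference for GLMs and doubly robust functionals under proportional asymptotics. arXiv:2408.06103.

Chioda, L. and M. Jansson (2009). Optimal invariant inference when the number of instruments is large. *Econometric Theory* 25.

Gill, R. D. and B. Y. Levit (1995). Applications of the van Trees inequality: a Bayesian Cramér–Rao bound. *Bernoulli* 1.

Hahn, J. (2002). Optimal inference with many instruments. *Econometric Theory* 18.

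Hahn, J., D. W. Hughes, G. Kuersteiner and W. K. Newey (2022). Efficient bias correction for cross-section and panel data. arXiv:2207.09943.

Koltchinskii, V. and M. Li (2023). Functional estimation in high-dimensional and infinite-dimensional models. arXiv:2310.16129.

Kong, W. and G. Valiant (2018). Estimating learnability in the sublinear data regime. *Advances in Neural Information Processing Systems* 31.

Lin, L., F. Su, W. Mou, P. Ding and M. Wainwright (2024). When is it worthwhile to jackknife? Breaking the quadratic barrier for Z-estimators. arXiv:2411.02909.

Liu, N., C. Li, Y. Gu and L. Liu (2026). Stabilized higher-order influence functions: statistical theory of a class of bilinear forms. arXiv:2607.04743.

Montanari, A. and A. S. Wein (2022). Equivalence of approximate message passing and low-degree polynomials in rank-one matrix estimation. arXiv:2212.06996.

Newey, W. K. (1990). Semiparametric efficiency bounds. *Journal of Applied Econometrics* 5.

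Pfanzagl, J. and W. Wefelmeyer (1978). A third-order optimum property of the maximum likelihood estimator. *Journal of Multivariate Analysis* 8.

Robins, J., L. Li, E. Tchetgen and A. van der Vaart (2008). Higher order influence functions and minimax estimation of nonlinear functionals. arXiv:0805.3040.

Robins, J., E. Tchetgen Tchetgen, L. Li and A. van der Vaart (2009). Semiparametric minimax rates. *Electronic Journal of Statistics* 3.

Stein, C. (1956). Efficient nonparametric testing and estimation. *Proceedings of the Third Berkeley Symposium* 1.

Verzelen, N. and E. Gassiat (2018). Adaptive estimation of high-dimensional signal-to-noise ratios. *Bernoulli* 24.
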